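\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\PP}{\mathbf P}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title[Liouville component of quantum limits]
{Quantum limits on hyperbolic manifolds\\ of every dimension have a Liouville component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every semiclassical measure on a compact hyperbolic manifold, of any dimension, dominates an absolute constant times the Liouville measure. The constant is $1/2$ in the absence of closed totally geodesic submanifolds other than geodesics. No arithmetic assumption is made. The result covers eigentensors of all orders, and hence the resonant states that generate all bands of Pollicott--Ruelle resonances.
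\end{abstract}

\maketitle
\addtocounter{section}{1}

This paper is about the high frequency behavior of Laplace eigenstates and of Pollicott--Ruelle resonant states on a compact connected oriented hyperbolic manifold $M=\Gamma\backslash\mathbb H^{n+1}$. Dyatlov, Faure and Guillarmou~\cite{DFG} identified the two kinds of states, band by band, and raised the question of their equidistribution. For eigenfunctions, full equidistribution is the quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RuSa}. We show that a definite part of the mass always equidistributes.

Fix $m\geq0$, and let $\Eig^m(\cdot)$ denote the eigenspaces of the Laplacian on trace-free divergence-free symmetric $m$-tensors. For $m=0$ these are the usual spaces of eigenfunctions. Consider a sequence $\lambda\to+\infty$ and nonzero tensors
\begin{equation}\label{e:f}
f\in\bigoplus_{|\lambda_j-\lambda|\leq w}\Eig^m\Big(\frac{n^2}4+m+\lambda_j^2\Big),\qquad w\log\lambda\to0 .
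\end{equation}
Exact eigenstates correspond to $w=0$. A \emph{semiclassical measure} is a measure $\mu$ such that, along some such sequence,
$$
\|f\|^{-2}\langle\Op_{1/\lambda}(b)f,f\rangle\to\int b\,d\mu\quad\text{for all }b\in C_c^\infty(T^*M).
$$
It is a probability measure on $S^*M\simeq SM$, invariant under the geodesic flow.

Let $\mu_M$ be the Liouville probability measure. Let $\Sigma$ run over the countably many closed connected immersed totally geodesic submanifolds with $2\leq\dim\Sigma\leq n$, and let $\mu_\Sigma$ be the Liouville probability measure on $S\Sigma$. These measures are ergodic. Separating them in the ergodic decomposition gives
\begin{equation}\label{e:dec}
\mu=\alpha\mu_M+\sum_\Sigma\alpha_\Sigma\mu_\Sigma+\mu' .
\end{equation}

\begin{theo}\label{t:main}
Let $M$ be a compact hyperbolic manifold of dimension $n+1\geq2$. Every semiclassical measure satisfies
$$
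\mu\geq c_0\,\mu_M,\qquad c_0=1/12000 .
$$
Moreover $\mu'(SM)\leq\alpha$ in~\eqref{e:dec}. In particular $\mu\geq\frac12\mu_M$ if $M$ contains no submanifold $\Sigma$ as above.
\end{theo}

The first assertion follows from the second and the following bound.

\begin{theo}\label{t:tg}
For every semiclassical measure and any closed immersed totally geodesic submanifolds $\Sigma_1,\dots,\Sigma_k$ of dimension at most $n$,
$$
\mu(S\Sigma_1\cup\dots\cup S\Sigma_k)\leq1-1/6000 .
$$
\end{theo}

\noindent\textbf{Remarks}. (i) Semiclassical measures therefore have full support, and for every open $\Omega\subset M$ normalized eigenstates satisfy
$$
\liminf_{\lambda\to\infty}\int_\Omega|f|^2\geq c_0\,\frac{\Vol(\Omega)}{\Vol(M)} .
$$

\noindent(ii) The constant $1/2$ applies to surfaces and to infinitely many commensurability classes of $3$-manifolds, see~\cite{KiMi}. We have not tried to optimize $c_0$. The method does not give $\alpha=1$.

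\noindent(iii) If $w\log\lambda$ is allowed to be a large constant, then $\mu$ can be carried by a closed geodesic, see~\cite{EsNo}.

We now turn to resonant states. By~\cite{DFG}, the states at nonreal resonances are sums of horocyclic derivatives of elements of the spaces $\Res^{m,0}_{\mathcal X}(-\frac n2-i\lambda)$, recalled in Section~\ref{s:res}. These elements are distributions, so we average them over small pieces of stable horospheres before taking their density. The notation $gn_x^+$ is explained in Section~\ref{s:geom}.

\begin{theo}\label{t:res}
Let $0\neq\mathbf u\in\Res^{m,0}_{\mathcal X}(-\frac n2-i\lambda)$ with $\lambda\to+\infty$, and let $\chi\in C_c^\infty(\R^n)$ be radial and nonzero. Every weak limit of the probability measures on $SM$ with density proportional to
$$
\Big|\int_{\R^n}\chi(\sqrt{2\lambda}\,x)\,\mathbf u(gn^+_x)\,dx\Big|^2
$$
is a semiclassical measure. In particular it dominates $c_0\mu_M$.
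\end{theo}

\smallsection{Previous results}
Quantum unique ergodicity is known for Hecke eigenfunctions on compact congruence surfaces by Lindenstrauss~\cite{Li}. We refer to~\cite{KiMi} for arithmetic results in higher dimensions, where totally geodesic submanifolds are the main obstacle. Without Hecke operators, a Haar component was obtained by Anantharaman--Silberman~\cite{AnSi} for certain spaces of higher rank. They use measure rigidity, which fails for geodesic flows.

In rank one, Anantharaman~\cite{An} and Anantharaman--Nonnenmacher~\cite{AnNo} proved entropy bounds, reaching half of the maximum. Full support on surfaces is due to Dyatlov--Jin~\cite{DyJi} and Dyatlov--Jin--Nonnenmacher~\cite{DJN}, through the fractal uncertainty principle of Bourgain--Dyatlov~\cite{BoDy18}. In higher dimensions Kim--Miller~\cite{KiMi}, using Cohen's theorem~\cite{Co}, showed that the support contains $SM$ or some $S\Sigma$. None of these results excludes measures that are singular with respect to $\mu_M$.

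The nonlinearity of the hyperbolic phase has been used in uncertainty estimates by Bourgain--Dyatlov~\cite{BoDy17} and Cohen--Dyatlov~\cite{CoDyA,CoDyB}. The last paper refers to work in preparation on entropy for surfaces. The weight $1/2$ is familiar from scars of quantum cat maps~\cite{FaNo}. Equidistribution of resonant states along a subsequence of density one is due to Anantharaman--Zelditch~\cite{AnZe} and Guillarmou--Hilgert--Weich~\cite{GHW}.

\section{Outline and structure}

\subsection{The argument}
The restriction of a resonant state to a stable horosphere is a distribution on $\R^n$. After a cutoff in phase space, its density in position sees $\mu$ at one end of an Ehrenfest time interval, and its density in frequency sees $\mu$ at the other end. To prove $\mu'(SM)+(1-\alpha)\leq1$ we therefore need an uncertainty principle for a set $X$ of $\mu'$-typical points and a set $Y$ of points that are not $\mu_M$-typical. These sets need not be porous, and their dimensions can be arbitrarily close to $n$.

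Let $T$ be the Fourier matrix restricted to $X\times Y$, at resolution $r$. We ask for the largest $\kappa$ such that $T$ is close in norm to a matrix whose rows have squared length at most $r^\kappa$. If $\kappa>n$, then $\|T\|$ is small. As in the fast Fourier transform of Cooley and Tukey, the matrix at resolution $r^2$ factors into two families of matrices at resolution $r$, with a diagonal phase in between. This reproduces the exponent $\kappa$.

Now dilate and rotate $Y$ by an amount less than $r$. The two families stay the same, and only the phase changes. The effect on the Fourier transform of a row is to translate its pieces, which usually moves them off $X$. Hence $\kappa$ improves unless the dilation lies in a thin set. If $\kappa$ could not be improved, we would obtain a family of geodesics with positive entropy that stays in such thin sets at many scales.

This is impossible because the stable and unstable foliations do not commute. Loops along them produce dilations, as in the high entropy method of Einsiedler--Katok~\cite{EiKa}. The loops are supplied by a finite version of the product structure of Ledrappier--Young~\cite{LeYo}. Sums of many such dilations are smooth along lines by the central limit theorem, an idea taken from Hochman~\cite{Ho}. By Ratner's theorem, the $\mu'$-typical points are sparse on lines.

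The last step fails for the measures $\mu_\Sigma$. For them, $X$ and $Y$ are neighborhoods of spheres, and we use the curvature of these spheres instead.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{s:geom} sets up the geometry and the test functions.
\item Section~\ref{s:res} passes from resonant states to functions on $\R^n$.
\item Section~\ref{s:fup} proves the uncertainty principle and Theorem~\ref{t:main}, assuming Proposition~\ref{p:orbits} and Theorem~\ref{t:tg}.
\item Sections~\ref{s:orbits} and~\ref{s:tg} prove these two statements.
\item Appendix~\ref{s:app} contains three elementary estimates.
\end{itemize}

\section{Geometry of the frame bundle}\label{s:geom}

\subsection{Horospherical subgroups}
Let $G=\mathrm{PSO}(1,n+1)$ act on Minkowski space with basis $e_0,\dots,e_{n+1}$, and identify $\R^n$ with the span of $e_2,\dots,e_{n+1}$. Put $Q=\Gamma\backslash G$ and $H=\mathrm{SO}(n)$, so that $SM=Q/H$. Functions and measures on $SM$ are identified with $H$-invariant ones on $Q$. Distances come from a left invariant metric on $G$, and $|p|$ is the distance from $p\in G$ to the identity.

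The geodesic flow is right multiplication by $A=\{a_t\}$, where $a_t(e_0\pm e_1)=e^{\pm t}(e_0\pm e_1)$. The stable and unstable groups $N^\pm=\{n_x^\pm\mid x\in\R^n\}$ fix $e_0\pm e_1$, and
\begin{equation}\label{e:n}
n_x^\pm(e_0\mp e_1)=(e_0\mp e_1)+2x+|x|^2(e_0\pm e_1),\qquad n_x^\pm a_t=a_tn^\pm_{e^{\mp t}x}.
\end{equation}
Put $P=AHN^+$. For small $p\in P$ and bounded $y$ we have
\begin{equation}\label{e:p}
pn_y^-=n^-_{p\cdot y}\,p',\qquad p'\in P,\quad |p'|\leq C|p|,
\end{equation}
and the map $y\mapsto p\cdot y$ is $C|p|$-close to the identity in $C^2$. For $p\in AH$ this map is linear. We use it to identify the Lie algebra of $AH$ with the matrices $Z$ that are the sum of a scalar and an antisymmetric matrix.

Points near a given $g_0\in G$ can be written in two ways:
\begin{equation}\label{e:chart}
g=g_0n_u^+zn_y^-=g_0n_v^-z'n_x^+,\qquad z,z'\in AH,\quad z'=c(u,v)z,
\end{equation}
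with $c$ smooth. Here $u$ and $v$ parametrize the backward and forward endpoints of the geodesic. Pairing $g(e_0+e_1)$ with $g_0n_u^+(e_0-e_1)$ shows that the $A$-component of $c(u,v)$ is $a_{\tau(u,v)}$, where $\tau=-\log(1-2u\cdot v+|u|^2|v|^2)$. Hence, in a small enough chart,
\begin{equation}\label{e:nonlin}
|\nabla_v\tau(u,v)-\nabla_v\tau(u',v)|\geq|u-u'| .
\end{equation}

\subsection{Test functions}
Let $\psi:SM\to[0,1]$ be smooth. We call $\psi$ \emph{sparse on lines} if, for some $M_0$ and all $g$, the mean of $x\mapsto\psi(gn_x^+)$ over every segment of length at least $M_0$ is at most $1/4$. We call it \emph{sparse on cubes} if the same holds for $y\mapsto\psi(gn_y^-)$ and cubes of side at least $M_0$.

\begin{lemm}\label{l:test}
Let $\mu$ be as in~\eqref{e:dec} and $\varepsilon>0$. There is $\psi$ sparse on cubes with $\int(1-\psi)\,d(\mu-\alpha\mu_M)<\varepsilon$. There is also $\psi$ sparse on lines with $\int(1-\psi)\,d\mu'<\varepsilon$.
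\end{lemm}
\begin{proof}
The measure $\mu-\alpha\mu_M$ is singular to $\mu_M$, and large cubes in horospheres equidistribute uniformly in $SM$ by unique ergodicity~\cite{BoMa}. This gives the first statement.

Choose a compact $K\subset SM$ with $\mu'(SM\setminus K)<\varepsilon$ that contains no point whose forward orbit equidistributes to $\mu_M$ or to some $\mu_\Sigma$. Let $U\subset N^+$ be a one-parameter subgroup. We claim that $K$ is null for every ergodic $U$-invariant probability measure $\rho$ on $Q$.

By Ratner's theorem~\cite{Ra}, $\rho$ is the homogeneous measure on a compact set $\Gamma Sg$, where $S\supset gUg^{-1}$ is a closed connected subgroup in which $\Gamma\cap S$ is cocompact. The group $S$ fixes no point of $\mathbb H^{n+1}$. It fixes no point at infinity either. Otherwise $\Gamma\cap S$ would be trivial or generated by a loxodromic element, and a horocycle would stay at bounded distance from a geodesic. A connected group of isometries with no such fixed points preserves a totally geodesic subspace $\Pi$ of dimension at least $2$ and induces all its direct isometries~\cite[\S4.4]{ChGr}.

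The forward endpoint of $g$ is the fixed point of $gUg^{-1}$, so it lies in $\partial\Pi$. Choose $x$ so that the backward endpoint of $gn_x^+$ lies in $\partial\Pi$ too. The translate of $\rho$ by $n_x^+$ then projects to $\mu_M$ or to some $\mu_\Sigma$. Translation by $N^+$ does not change forward time averages, so $\rho(K)=0$.

Take smooth $\psi_k\downarrow1_K$. By Dini's theorem, $\int\psi_k\,d\rho\to0$ uniformly over all $U$-invariant probability measures. Hence for large $k$ all long $U$-averages of $\psi_k$ are at most $1/4$. The other directions in $N^+$ are conjugate to $U$ under $H$.
\end{proof}

\section{Horospherical averages of resonant states}\label{s:res}

The construction below is a version of the microlocal lifts in~\cite{Li,SiVe}. We write $\mathcal R(g)$ for right translation on $L^2(Q)$ and $D_tv(x)=e^{-nt/2}v(e^{-t}x)$. The Fourier transform is unitary.

\subsection{An isometry}
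Let $\sigma$ be the representation of $H$ on trace-free symmetric $m$-tensors over $\R^n$, and let $s=\frac n2+i\lambda_j$. An element of $\Res^{m,0}_{\mathcal X}(-s)$ is a distribution $\mathbf u_j$ on $Q$, with values in these tensors, such that
\begin{equation}\label{e:u}
\mathbf u_j(gha_tn_y^-)=e^{st}\sigma(h)^{-1}\mathbf u_j(g),\qquad h\in H .
\end{equation}
By~\cite[Lemma~5.6 and Theorem~6]{DFG}, each component $f_j$ of $f$ in~\eqref{e:f} is the integral of such a $\mathbf u_j$ over the fibers of $SM$. Put
$$
\delta=(2\lambda)^{-1/2},\qquad J_jv(g)=\delta^{n/2}\int v(x)\,\mathbf u_j(gn^+_{\delta x})\,dx .
$$
For $v\in C_c^\infty(\R^n)$ this function is smooth. Indeed $N^+HAN^-$ is open in $G$, so by~\eqref{e:u} it is a convolution of $\mathbf u_j$ with a test function on $G$. By~\eqref{e:n} and~\eqref{e:u},
\begin{equation}\label{e:int}
\mathcal R(n^+_{\delta x})J_jv=J_j\big(v(\cdot-x)\big),\qquad \mathcal R(a_t)J_j=e^{i\lambda_jt}J_jD_t .
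\end{equation}

\begin{lemm}\label{l:iso}
We have $\|J_jv\|=c_j\|v\|$ for a constant $c_j$. The components of $J_jv$ and $J_kv'$ are orthogonal when $\lambda_j\neq\lambda_k$.
\end{lemm}
\begin{proof}
The form $\|J_jv\|^2$ is translation invariant, so it equals $\int|\hat v|^2d\rho$ for a measure $\rho$. It is also invariant under $D_t$ and $H$. For $n\geq2$ this makes $\rho$ a multiple of Lebesgue measure. For $n=1$ we apply Schur's lemma to the spherical principal series instead. By~\eqref{e:u}, the Casimir operator acts on the components by $\lambda_j^2$ plus a constant, which gives orthogonality.
\end{proof}

Multiply $f$ by a constant so that $\sum c_j^2=1$. Then $J=\sum J_j$ is an isometry on $L^2(\R^n)$. It is also bounded on matrix valued $v$.

\begin{lemm}\label{l:mod}
For Schwartz $v$ and $y\in\R^n$,
$$
\|\mathcal R(n^-_{\delta y})Jv-J(e^{-ix\cdot y}v)\|\leq C\delta^2|y|\big(\||x|v\|+\||x|^2\nabla v\|+|y|\,\||x|^2v\|\big).
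$$
\end{lemm}
\begin{proof}
In the boundary coordinate $x$ of~\eqref{e:n}, $n^-_{ty}$ is the flow of $V(x)=|x|^2y-2(x\cdot y)x$. Write $n^-_{ty}n_x^+\in n^+_{x'}ha_{t'}N^-$. Then $x'$ is the image of $x$ under this flow, and $e^{t'}h$ is its differential. By~\eqref{e:u},
$$
\partial_t|_{t=0}\,\mathbf u_j(gn^-_{ty}n_x^+)=\big(V\cdot\partial_x-2s\,x\cdot y-2\,d\sigma(yx^T-xy^T)\big)\mathbf u_j(gn_x^+).
$$
Replace $x,y$ by $\delta x,\delta y$ and integrate by parts. Since $2s\delta^2=i+\OO(\delta^2)$, the generator of $\mathcal R(n^-_{t\delta y})$ sends $Jv$ to $J(-i(x\cdot y)v)$, up to an error of norm $C\delta^2|y|(\||x|v\|+\||x|^2\nabla v\|)$. Duhamel's formula completes the proof.
\end{proof}

\subsection{Densities}
Let $\nu_v=|Jv|^2dg$ and $b_t(g)=b(ga_t)$. The norm $\|b\|_{\Lip}$ includes $\|b\|_\infty$. Fix a real radial $\chi\in C_c^\infty(\{|x|<1\})$ with $\|\chi\|=1$, and put $\nu=\nu_\chi$.

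\begin{lemm}\label{l:dens}
For unit vectors $v$ in a bounded set of Schwartz functions,
$$
|\nu_v(b_t)-\nu(b)|\leq C\delta e^{|t|}\|b\|_{\Lip}+Cw|t|\,\|b\|_\infty .
$$
\end{lemm}
\begin{proof}
Let $B=J^*bJ$, and let $W_z$, $z\in\R^{2n}$, be the phase space translations. By~\eqref{e:int} and Lemma~\ref{l:mod},
$$
|\langle BW_z\chi,v\rangle-\langle B\chi,W_z^*v\rangle|\leq C\delta(1+|z|)^4\|b\|_{\Lip}.
$$
The function $c(z)=(2\pi)^{-n}\langle v,W_z\chi\rangle$ decays rapidly. The reproducing formula gives $v=\int c(z)W_z\chi\,dz$ and $\chi=\int\overline{c(z)}W_z^*v\,dz$. Integrating against $c$ proves the case $t=0$. Next, \eqref{e:int} gives
\begin{equation}\label{e:shift}
\nu_v(b_t)=\nu_{D_{-t}v}(b)+\OO(w|t|\,\|b\|_\infty),
\end{equation}
which proves the case $|t|\leq1$. For general $t$, sum over steps of length at most one and use $\|b_t\|_{\Lip}\leq Ce^{|t|}\|b\|_{\Lip}$.
\end{proof}

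\begin{lemm}\label{l:ident}
If $f$ has semiclassical measure $\mu$, then $\nu\to\mu$ weakly.
\end{lemm}
\begin{proof}
By~\eqref{e:n}, the set $n_x^+a_{\log(1+|x|^2)}N^-$ contains a rotation $k(x)\in\mathrm{SO}(n+1)$. These rotations give stereographic coordinates on the fiber of $SM$. Therefore
$$
f_j(g)=\int v_j(x)\mathbf u_j(gn_x^+)\,dx,\qquad v_j(x)=2^n(1+|x|^2)^{-n/2+i\lambda_j}k(x),
$$
with $k(x)$ acting on tensors. A shrinking neighborhood of the omitted point contributes nothing, by Lemma~\ref{l:iso} applied after a rotation. In particular $\|f\|\leq C$.

Take $0\neq\phi\in C_c^\infty(\R^n\times\R)$, radial in $x$, and put
$$
\mathcal Tf(g,\tau)=\delta^{-n/2}\iint f(gn^+_{\delta x}a_{\delta t})e^{-i(\lambda\delta+\tau)t}\phi(x,t)\,dx\,dt,\qquad|\tau|\leq\frac1{4\delta}.
$$
This pairs $f$ with a wave packet of width $\delta$, centered at the covector $\xi$ of length $1+2\delta\tau$ in the direction of $g$. Up to a constant, $|\mathcal Tf|^2dg\,d\tau$ is the corresponding Husimi measure. Husimi measures with uniformly Schwartz profiles have mass $\OO(\|f\|^2)$. When the profiles are normalized and converge, they have the same limit as $\langle\Op(\cdot)f,f\rangle$. For a fixed profile this is standard, see~\cite{LiPa}, and a profile depending on the center is treated by expanding it in Hermite functions.

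The operator $\lambda^{-2}\Delta-|\xi|^2$ turns our packet into $\delta$ times another such packet, and $(\lambda^{-2}\Delta-1)f=\OO(\delta^2)$. Hence $\iint\tau^2|\mathcal Tf|^2\leq C$, and it suffices to consider bounded $\tau$.

By~\eqref{e:int}, $\mathcal Tf(\cdot,\tau)=\sum J_jV_{j,\tau}$, where
$$
V_{j,\tau}(z)=\iint e^{i(\lambda_j-\lambda)\delta t-i\tau t-n\delta t/2}\phi(x,t)\,v_j\big(e^{-\delta t}\delta(z-x)\big)\,dx\,dt .
$$
This converges pointwise, uniformly in $j$, to the Schwartz function
$$
V_\tau(z)=2^n\iint e^{-i\tau t+i|z-x|^2/2}\phi(x,t)\,dx\,dt.
$$
For large $|z|$, the gradient of the phase in $(x,t)$ is comparable to $|z|/(1+\delta|z|)$, and its higher derivatives are bounded. The amplitude and its derivatives are $\OO((1+\delta|z|)^{-n})$. Integrating by parts $n$ times gives $|V_{j,\tau}(z)|\leq C(1+|z|)^{-n}$, so the convergence holds in $L^2$.

Lemma~\ref{l:dens} now gives $\int b|\mathcal Tf(\cdot,\tau)|^2dg=\|V_\tau\|^2\nu(b)+o(1)$. Since $V_\tau$ is not identically zero, any weak limit of $\nu$ is proportional to $\mu$. Both are probability measures.
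\end{proof}

Lemmas~\ref{l:dens} and~\ref{l:ident} reduce Theorem~\ref{t:res} to Theorem~\ref{t:main}.

\subsection{Position and frequency}
Put $T_0=\log(1/\delta)$.

\begin{prop}\label{p:F}
For $1\leq R\leq\delta^{-1/4}$ there is a unit vector $F(g,x)$ in $L^2(Q\times\R^n)$ with the following properties. It is supported in $|x|\leq R$, and its Fourier transform $\hat F(g,\xi)$ in $x$ has norm $\OO(R^{-2})$ on $|\xi|>R$. For $|b|\leq1$ and $|t|\leq2T_0$,
\begin{align*}
\iint b(gn^+_{\delta x}a_t)|F|^2&=\nu(b)+\OO\big(\delta e^{|t+\log R|}\|b\|_{\Lip}+wT_0\big),\\
\iint b(gn^-_{\delta\xi}a_t)|\hat F|^2&=\nu(b)+\OO\big(\delta e^{|t-\log R|}\|b\|_{\Lip}+wT_0+R^{-2}\big).
\end{align*}
\end{prop}
\begin{proof}
Let $F(g,x)=R^{-n/2}\chi(x/R)\,(JD_{-\log R}\hat\chi)(gn^+_{\delta x})$. The first formula follows from the invariance of $dg$, \eqref{e:shift} and Lemma~\ref{l:dens}.

By~\eqref{e:int}, $F(\cdot,x)$ is $J$ applied to $z\mapsto\chi(x/R)\hat\chi(R(z-x))$. Replacing $\chi(x/R)$ by $\chi(z/R)$ costs $\OO(R^{-2})$ in $L^2(dx\,dz)$. The Fourier transform in $x$ then becomes $R^{-n/2}\chi(\xi/R)e^{-iz\cdot\xi}D_{\log R}\chi(z)$. By Lemma~\ref{l:mod},
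$$
\hat F(g,\xi)=R^{-n/2}\chi(\xi/R)\,(JD_{\log R}\chi)(gn^-_{\delta\xi})+\OO_{L^2}(R^{-2}+\delta^2R^4).
$$
The remaining assertions follow as before.
\end{proof}

We will combine this proposition with the following inequality for two orthogonal projections:
\begin{equation}\label{e:two}
\|P_1F\|^2+\|P_2F\|^2\leq1+\|P_1P_2\| .
\end{equation}

\section{An uncertainty principle for typical points}\label{s:fup}

\subsection{Statement}
Fix $\psi_0$ sparse on cubes and $\psi_1$ sparse on lines. Let $\eta\in(0,1)$ be an exponent for both in Lemma~\ref{l:ld}, and put
$$
a=\frac\eta{10n},\qquad\beta=\frac{a\eta}{64n},\qquad\varepsilon_0=\varepsilon_1=\frac15,\qquad\varepsilon_2=\frac\beta{10}.
$$
Then fix another function $\psi_2$ sparse on lines.

In this section and the next, the asymptotic parameter is $\ell\to\infty$, with $e^\ell$ an integer. Constants in $\OO(\cdot)$ do not depend on $\ell$ or on points of $Q$, but they may depend on the level $i$. Put $L_i=2^i\ell$ and $r_i=e^{-L_i}$.

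Let $X_i(g)$ be the set of $x\in r_i\Z^n$ with $|x|_\infty\leq1+2^{-i}$ such that
\begin{equation}\label{e:X}
\frac1\ell\int_{j\ell}^{(j+1)\ell}\psi_k(gn_x^+a_{-t})\,dt\geq1-(1+2^{-i})\varepsilon_k\quad\text{for }0\leq j<2^i
\end{equation}
and $k=1,2$. Define $Y_i(g)$ in the same way, with $k=0$ and $gn_y^-a_t$ in place of $gn_x^+a_{-t}$. The terms $2^{-i}$ leave room for rounding: moving $x$ by $\OO(e^{-L})$ changes an integral over times in $[0,L]$ by $\OO(1)$. Set
$$
T_i(g,g')=\big(r_i^{n/2}e^{\mathrm ix\cdot y/r_i}\big)_{x\in X_i(g),\ y\in Y_i(g')} .
$$
We write $A_x$ for row $x$ of a matrix $A$. By Lemmas~\ref{l:schur} and~\ref{l:ld},
\begin{equation}\label{e:triv}
\|T_i\|=\OO(1),\qquad\|(T_i)_x\|^2=r_i^n\,\#Y_i=\OO(r_i^\eta).
\end{equation}

\begin{theo}\label{t:fup}
There are $i$ and $c>0$ such that $\|T_i(g,g')\|\leq e^{-c\ell}$ for all large $\ell$ and all $g,g'\in Q$.
\end{theo}

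\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $\varepsilon>0$. By Lemma~\ref{l:test} and Markov's inequality, we can choose $\psi_0,\psi_1$, and then $\psi_2$, so that the time average of $\psi_k$ exceeds $1-\varepsilon_k/2$ outside a set of measure $\varepsilon$. The measure here is $\mu-\alpha\mu_M$ for $k=0$ and $\mu'$ for $k=1,2$. Take $i$ from Theorem~\ref{t:fup}, and put $R=e^{L_i/2}$.

Split $[-L_i/2,L_i/2]$ into $2^i$ intervals of length $\ell$. For each interval, apply to the average of $\psi_k(ga_t)$ over it a fixed smooth cutoff that vanishes below $1-\varepsilon_k$ and equals one above $1-\varepsilon_k/2$. Let $b_+$ be the product of the resulting functions for $k=1,2$, and $b_-$ the product for $k=0$. Then $\|b_\pm\|_{\Lip}=\OO(R/\ell)$. By the ergodic theorem, for large $\ell$,
$$
\mu(b_+)\geq\mu'(SM)-3\varepsilon,\qquad\mu(b_-)\geq1-\alpha-2\varepsilon .
$$

On $L^2(Q\times\R^n)$, let $P_1$ be the projection in position onto the set $\{|x|\leq R,\ b_+(gn^+_{\delta x}a_{-T_0})>0\}$. Let $P_2$ be the projection in frequency onto $\{|\xi|\leq R,\ b_-(gn^-_{\delta\xi}a_{T_0})>0\}$. By~\eqref{e:n}, on these sets the points of $r_i\Z^n$ nearest to $x/R$ and $\xi/R$ belong to $X_i(ga_{L_i/2-T_0})$ and $Y_i(ga_{T_0-L_i/2})$. Since $R^{-2}=r_i$, Lemma~\ref{l:schur} gives $\|P_1P_2\|=\OO(e^{-c\ell})$.

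Apply~\eqref{e:two} and Proposition~\ref{p:F}, and let $\lambda\to\infty$. We get $\mu(b_+)+\mu(b_-)\leq1+\OO(1/\ell)$. Letting $\ell\to\infty$ and then $\varepsilon\to0$ gives $\mu'(SM)\leq\alpha$. Finally, Theorem~\ref{t:tg} gives
$$
2\alpha\geq\alpha+\mu'(SM)=1-\sum_\Sigma\alpha_\Sigma\geq\frac1{6000}.\qedhere
$$
\end{proof}

\subsection{Thin sets}
Fix a base level $i_0\geq4$ and a number $c'\in(0,a)$, both to be chosen later. Put $\theta=r_{i_0}^{c'}$.

\begin{defi}\label{d:thin}
Let $j\geq i_0$ and $r=r_j$. For $\mathcal E\subset Q$ put
$$
\mathcal E^{[C]}=\{gpn_y^-\mid g\in\mathcal E,\ p\in P,\ |p|\leq Cr^{2+2a},\ |y|\leq C\}.
$$
A set $\mathcal E$, depending on $\ell$, is \textbf{thin of level $j$} if for each $C$ there is $C'$ with the following property for large $\ell$. For every $g\in Q$ there is a finitely supported probability law on triples $(x',d,X)$, where $x',d\in\R^n$, $r^{1-5a}\leq|d|\leq C'$ and $X$ is one of the sets $X_j(\cdot)$, such that
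$$
\PP\big(\dist(x'+r^{-1}Z^Td,\,X)\leq C'r\big)\geq\theta^3/C'
$$
for every $Z$ in the Lie algebra of $AH$ with $|Z|\leq Cr^{1+a}$ and $ge^Z\in\mathcal E^{[C]}$.
\end{defi}

By~\eqref{e:p}, an enlargement of $\mathcal E^{[C]}$ is contained in another enlargement of $\mathcal E$. A \emph{thin system up to level $i$} is a collection of sets $\mathcal E_{j,t}$, each thin of level $j$, indexed by $i_0\leq j<i$ and $t\in L_{j+1}\Z\cap[0,L_i)$. A point $g$ \emph{follows} the system if $ga_t\in\mathcal E_{j,t}^{[C_i]}$ for all $j,t$. Here $C_i$ is a constant independent of $\ell$, regarded as part of the system.

A \emph{slab} is the region between two parallel hyperplanes. A subset of $\R^n$ is \emph{$(t,t')$-flat} if its intersection with any ball of radius $e^{-t}$ is covered by $\OO(1)$ slabs of thickness $e^{-t'}$. The next statement is proved in Section~\ref{s:orbits}.

\begin{prop}\label{p:orbits}
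There are $I\in\mathbb N$ and $c'\in(0,a)$ with the following property. Let $i_0\geq4$ and $i=i_0+I$. There is no sequence $\ell\to\infty$ of points $g'\in Q$, thin systems up to level $i$, and random vectors $y\in[-2,2]^n$ such that
\begin{enumerate}
\item $g'n_y^-$ follows the system almost surely;
\item $\PP(y\in E)=\OO(e^{-\eta(t'-t)/4})$ for all $(t,t')$-flat sets $E$ with $t\geq0$ and $t+L_{i_0}\leq t'\leq L_i$.
\end{enumerate}
\end{prop}

\subsection{Approximation by matrices with short rows}
Let $\kappa_i$ be the supremum of all $\kappa$ with the following property: for some $c>0$ and all large $\ell$, every $T_i(g,g')$ is within $e^{-c\ell}$ in operator norm of a matrix $A$ with $\sup_x\|A_x\|^2\leq r_i^\kappa$. By~\eqref{e:triv}, $\kappa_i\geq\eta$.

For a matrix $T$ and $\gamma>0$, let $\Phi_T$ be the spectral projection of $T^*T$ onto $[\gamma^2,\infty)$. For any matrix $A$ and vector $v$,
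\begin{equation}\label{e:Phi}
\|T-A\Phi_T\|\leq\gamma+\|T-A\|,\qquad\|\Phi_Tv\|\leq\gamma^{-1}\|Tv\| .
\end{equation}

\begin{lemm}\label{l:induct}
Let $\kappa_-<\kappa_{i_0}$. There is $c>0$, with $\gamma:=e^{-c\ell}\geq\theta$, such that the following holds for each $i\geq i_0$ and large $\ell$. There are matrices $A=A_i(g,g')$ and, for each $g$ and $x\in X_i(g)$, a thin system up to level $i$ that does not depend on $g'$, such that
$$
\|T_i(g,g')-A\|=\OO(\gamma),\quad\|A_x\|^2=\OO(r_i^{\kappa_-}),\quad\sum_{y\ \mathrm{bad}}|A(x,y)|^2=\OO(\theta r_i^{\kappa_-}).
$$
Here $y$ is bad if $g'n_y^-$ does not follow the system.
\end{lemm}
\begin{proof}
For $i=i_0$ the system is empty and we use the definition of $\kappa_{i_0}$. We now pass from $i$ to $i+1$, writing $r=r_i$.

\emph{1. Reference points.} Take finitely many small pieces of $P$-orbits as transversals to the $N^-$-orbits in $Q$, and let $\mathcal N$ be the union of maximal $r^{1+a}$-separated subsets of them. With enough transversals, each $g'\in Q$ can be written as
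$$
g'=\bar gpn^-_{y_*},\qquad\bar g\in\mathcal N,\quad p\in P,\quad|p|\leq r^{1+a},\quad|y_*|\leq2^{-i-2}.
$$
A bounded piece of an $N^-$-orbit crosses the transversals $\OO(1)$ times. Hence each point has only $\OO(1)$ such representations with $|p|=\OO(r^{1+a})$ and $|y_*|=\OO(1)$.

\emph{2. Factorization.} For $x\in X_{i+1}(g)$ and $y\in Y_{i+1}(g')$ write
$$
x=x_1+rx_0,\qquad p\cdot(y+y_*)=y_1+ry_0+\OO(r^2),
$$
with $x_0,x_1,y_0,y_1\in r\Z^n$ and $|x_0|_\infty,|y_0|_\infty\leq1$. By~\eqref{e:n}, \eqref{e:p} and the room left in~\eqref{e:X},
$$
x_1\in X_i(g),\quad x_0\in X_i(g_{x_1}),\quad y_1\in Y_i(\bar g),\quad y_0\in Y_i(\bar g_{y_1}),
$$
where $g_{x_1}=gn^+_{x_1}a_{-L_i}$ and $\bar g_{y_1}=\bar gn^-_{y_1}a_{L_i}$. On the set of all such pairs $(x_1,x_0)$ and $(y_1,y_0)$, define the matrix $\widetilde T_p$ with entries
\begin{equation}\label{e:fact}
T_i(g_{x_1},\bar g)(x_0,y_1)\ e^{\mathrm ix_1\cdot(p^{-1}\cdot y_1)/r^2}\ T_i(g,\bar g_{y_1})(x_1,y_0).
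\end{equation}
Define $\widetilde A_p$ by replacing both $T_i$ with $A_i$. These matrices are products of two block diagonal operators and a unitary diagonal one. Hence
$$
\|\widetilde T_p-\widetilde A_p\|=\OO(\gamma),\qquad\|(\widetilde A_p)_x\|^2=\OO(r^{2\kappa_-}).
$$

We have $y+y_*=p^{-1}\cdot y_1+ry_0+\OO(r^2)$. So the phase $x\cdot(y+y_*)/r^2$ differs from the total phase of~\eqref{e:fact} by $(x_1,x_0)\cdot V(y)$, with $V$ bounded. Thus $T_{i+1}(g,g')$ is obtained from $\widetilde T_p$ by three operations:
\begin{itemize}
\item pulling back under maps whose fibers have $\OO(1)$ elements;
\item multiplying rows by unimodular numbers;
\item multiplying entries by $e^{\mathrm i(x_1,x_0)\cdot V(y)}$.
\end{itemize}
By Lemma~\ref{l:schur}, these operations increase operator norms and row norms by at most a constant factor.

\emph{3. Shortening rows.} Put
$$
\mathcal E(x)=\big\{\bar gp\ \big|\ \bar g\in\mathcal N,\ |p|\leq r^{1+a},\ \|\widetilde T_p(\widetilde A_p)_x^*\|^2>\theta^3r^{2\kappa_-}\big\}.
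$$
If $\bar gp\notin\mathcal E(x)$, replace row $x$ of $\widetilde A_p$ by row $x$ of $\widetilde A_p\Phi_{\widetilde T_p}$. By~\eqref{e:Phi}, the new row has squared norm at most $\theta r^{2\kappa_-}$, and the distance to $\widetilde T_p$ remains $\OO(\gamma)$. Define $A_{i+1}(g,g')$ by applying the three operations of Step~2.

The system for $x$ consists of $\mathcal E_{i,0}=\mathcal E(x)$, the system of $(g_{x_1},x_0)$, and the system of $(g,x_1)$ with its times shifted by $L_i$. It does not depend on $g'$. Up to time $L_{i+1}$, the orbits of $g'n_y^-$ and $\bar gn^-_{y_1+ry_0}$ differ by bounded elements of $N^-$ and by elements of $P$ of size $\OO(r^{1+a})$. Moreover $r^{1+a}\leq r_j^{2+2a}$ for $j<i$. Choose $C_{i+1}$ large. In a row that was not replaced, $y$ can then be bad only if $y_1$ or $y_0$ is bad. This gives the three bounds in the lemma.

\emph{4. The set $\mathcal E(x)$ is thin.} Fix $g_*\in Q$, and suppose that $g_*e^Z\in\mathcal E(x)^{[C]}$ with $|Z|\leq Cr^{1+a}$. Since $AH$ normalizes $N^-$, Step~1 gives $\OO(1)$ pairs $(\bar g,p_0)$, depending only on $g_*$ and $C$, with the following property. For one of them, the inequality defining $\mathcal E(x)$ holds at some $p$ within $\OO(r^{2+2a})$ of $p_0e^Z$. By averaging laws, it suffices to treat a single pair.

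Put $d=x_1'-x_1$. The entry of $\widetilde T_p(\widetilde A_p)_x^*$ at $(x_1',x_0')$ equals
\begin{equation}\label{e:entry}
\sum_{y_1}r^{n/2}e^{\mathrm ix_0'\cdot y_1/r}\,e^{\mathrm id\cdot(p^{-1}\cdot y_1)/r^2}\,c_d(y_1),
\end{equation}
where
$$
c_d(y_1)=\overline{A_i(g_{x_1},\bar g)(x_0,y_1)}\ \big(T_i(g,\bar g_{y_1})A_i(g,\bar g_{y_1})^*\big)(x_1',x_1).
$$
The coefficients $c_d$ do not depend on $p$. By~\eqref{e:triv},
$$
\sum_d\|c_d\|^2=\OO(r^{2\kappa_-}),\qquad\|c_d\|^2=\OO(r^{2\kappa_-+\eta}).
$$
There are $\OO(r^{-5na})$ values of $d$ with $|d|<r^{1-5a}$. They contribute $\OO(r^{2\kappa_-+\eta/2})$ to the squared norm of~\eqref{e:entry}, and we discard them. We also replace $p^{-1}\cdot y_1$ by $p_0^{-1}\cdot y_1-Zy_1$. This changes the phase by $\OO(r^{2a})$, so the error has squared norm $\OO(r^{2\kappa_-+4a})$. Both errors are $o(\theta^3r^{2\kappa_-})$, because $\theta\geq r^a$.

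The entry has now become $G_d(x_0'-r^{-1}Z^Td)$, where
$$
G_d(x')=\sum_{y_1}r^{n/2}e^{\mathrm ix'\cdot y_1/r}e^{\mathrm id\cdot(p_0^{-1}\cdot y_1)/r^2}c_d(y_1).
$$
For $x'\in r\Z^n\cap[-3,3]^n$, give the triple $(x',d,X_i(g_{x_1'}))$ the weight $\sup|G_d|^2$, taken over the $r$-cube centered at $x'$. The total weight is $\OO(r^{2\kappa_-})$ by Lemma~\ref{l:schur}. The triples with $x'+r^{-1}Z^Td$ within $\OO(r)$ of $X_i(g_{x_1'})$ have weight at least $\frac12\theta^3r^{2\kappa_-}$. Normalizing the weights gives the law required in Definition~\ref{d:thin}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:fup}}
If some $\kappa_i$ exceeds $n$, the theorem follows from the Hilbert--Schmidt bound, since $\#X_i=\OO(r_i^{-n})$. Suppose instead that $\kappa:=\limsup\kappa_i\leq n$.

Take $I$ and $c'$ from Proposition~\ref{p:orbits}. Choose $\kappa_-<\kappa<\kappa_+$ with $\kappa_+-\kappa_-\leq2^{-I-2}c'$. Then choose $i_0\geq4$ so that $\kappa_{i_0}>\kappa_-$ and $\kappa_i<\kappa_+$, where $i=i_0+I$. With $r=r_i$ we have $r^{\kappa_--\kappa_+}\leq\theta^{-1/4}$.

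Let $T=T_i(g,g')$, let $A$ be given by Lemma~\ref{l:induct}, and put $A'=A\Phi_T$. We have $\|T-A'\|=\OO(\gamma)$ and $\kappa_i<\kappa_+$. So along a sequence $\ell\to\infty$ there are $g,g',x$ with
$$
\langle A_x,A'_x\rangle=\|A'_x\|^2\geq r^{\kappa_+}.
$$
Let $y$ be random, with probabilities proportional to $|A(x,y)A'(x,y)|$. By the Cauchy--Schwarz inequality and~\eqref{e:Phi},
$$
\PP(y\text{ is bad})=\OO(\theta^{1/4}),\qquad\PP(y\in E)=\OO(\theta^{-5/4})\,\|T1_E\|\quad\text{for every set }E .
$$

Let $E$ be as in condition (2) of Proposition~\ref{p:orbits}. Since $t'-t\geq16\ell$, every point within $\OO(re^t)$ of $X_i(g)$ has $\psi_1$-average at least $1/2$ over the times $[L_i-t',L_i-t]$. By Lemma~\ref{l:ld}, such points have density $\OO(e^{-\eta(t'-t)})$ on every segment of length $re^{t'}$. Lemmas~\ref{l:schur} and~\ref{l:slab} give $\|T1_E\|=\OO(e^{-\eta(t'-t)/2})$. Also $\theta^{-5/4}\leq e^{\eta(t'-t)/4}$.

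After conditioning on $y$ not being bad, both conditions of Proposition~\ref{p:orbits} hold. This is a contradiction.\qed

\section{Orbits cannot remain in thin sets}\label{s:orbits}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. The \emph{total correlation} of $\zeta_1,\dots,\zeta_k$ is $\sum\HH(\zeta_l)-\HH(\zeta_1,\dots,\zeta_k)$. It does not increase when each $\zeta_l$ is replaced by a function of itself. We also use the following consequence of the monotonicity of relative entropy. If an event has probability $p_0$ when two variables are made conditionally independent, and their conditional mutual information is $\II$, then its actual probability is at most
\begin{equation}\label{e:fano}
(\II+1)/\log(1/p_0).
\end{equation}

\subsection{Sums of almost independent vectors}

\begin{lemm}\label{l:sum}
There are an even $k$ and $\varepsilon_*>0$, independent of $j$, with the following property. Let $X=X_j(g)$, $r=r_j$, $L=L_j$, and $x'\in\R^n$. For large $\ell$, there are no random vectors $\zeta_1,\dots,\zeta_k\in r\Z^n$ in the unit ball such that
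\begin{itemize}
\item $\dist(x'+\sum\zeta_l,X)=\OO(r)$ almost surely;
\item $\frac1k\sum\HH(\zeta_l)\geq4n\beta L$;
\item the total correlation is at most $\varepsilon_*L$.
\end{itemize}
\end{lemm}
\begin{proof}
Let $\mathcal D_s\zeta$ be the dyadic cube of side $2^{-s}$ containing $\zeta$. Choose the integer $s$ uniformly at random with $r\leq2^{-s}\leq1$.

Call $\zeta_l$ \emph{active} if its variance given $\mathcal D_s\zeta_l$ is at least $v_04^{-s}$. Fix an integer $q_0\geq(n+1)/(n\beta)$. If $v_0$ is small, an inactive vector lies mostly in $2^n$ cubes of side $2^{-s-q_0}$. In that case $\mathcal D_{s+q_0}\zeta_l$ has at most $n+1$ bits of conditional entropy, and in every case it has at most $nq_0$ bits. By the chain rule, the mean of this entropy over $s$, $l$ and the cubes is at least $4n\beta q_0-o(1)$ bits. So the mean proportion of active vectors is at least $2\beta$. Therefore, with probability at least $\beta$, at least $\beta k$ of them are active.

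Given $s$ and all the cubes $\mathcal D_s\zeta_l$, let $\zeta_l^*$ be independent, each with the law of $\zeta_l$ given its own cube. Suppose that $\beta k$ vectors are active. The covariance of $2^sk^{-1/2}\sum\zeta_l^*$ then has its largest eigenvalue in $[\beta v_0/n,n]$. By the Lindeberg central limit theorem, this sum approaches a Gaussian in the bounded Lipschitz metric as $k\to\infty$, uniformly in everything else.

A one-dimensional Gaussian is a mixture of uniform laws on segments, and $\psi_2$ is sparse on lines. So we can choose $M_1$, and then $k$, such that on this event
$$
\mathbf E\,\psi_2\big(gn^+_{x'+\sum\zeta_l^*}\,a_{-t}\big)\leq1/3\quad\text{whenever}\quad M_1\leq e^t2^{-s}\sqrt k\leq2M_1 .
$$
Averaging over these $t$, over the cubes and over $s$, the expectation is at most $1-2\beta/3$.

Choose $q$ so that rounding all the vectors to scale $2^{-s-q}$ changes this function by at most $\beta/100$. Let $\mathrm{TC}_s$ be the total correlation of the cubes $\mathcal D_s\zeta_l$. The conditional relative entropy of $(\mathcal D_{s+q}\zeta_l)_l$ with respect to $(\mathcal D_{s+q}\zeta^*_l)_l$ is $\mathrm{TC}_{s+q}-\mathrm{TC}_s$. Its mean over $s$ is at most $q\varepsilon_*$. By Pinsker's inequality, if $\varepsilon_*$ is small, we may replace $\zeta_l^*$ by $\zeta_l$ and obtain
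$$
\frac1L\int_0^L\mathbf E\,\psi_2\big(gn^+_{x'+\sum\zeta_l}\,a_{-t}\big)\,dt\leq1-\beta/2+o(1).
$$
By~\eqref{e:X}, the left side is at least $1-\beta/5-o(1)$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:orbits}}
Take $k$ and $\varepsilon_*$ from Lemma~\ref{l:sum}. Let $\varepsilon>0$ be small, let $K\geq1/\varepsilon$ be a power of two, and put $c'=\min(\varepsilon,a/2)$. We choose $I$ large depending on $\varepsilon$, $K$ and $a$. Below, the constant $C$ in a bound $C\varepsilon L$ is independent of $\varepsilon$, $I$ and $i_0$.

Suppose that a sequence as in the proposition exists, and put $g_t=g'n_y^-a_t$.

\emph{1. A scale with product structure.} Partition a bounded fundamental domain $D\subset G$ into finitely many sets, each inside a chart~\eqref{e:chart}. Lift the orbit to $G$, write $g_t\in\gamma_tD$ with $\gamma_t\in\Gamma$, and put $\gamma_{t,t'}=\gamma_t^{-1}\gamma_{t'}$.

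For $\Lambda$ among the numbers $L_j$, let $e(\Lambda)$ be the mean of $\HH(\gamma_{t,t+\Lambda})/\Lambda$ over $t\in\Lambda\Z\cap[0,L_i)$. It is nonincreasing in $\Lambda$, by subadditivity, and it is at most $n+o(1)$. If $I$ is large, there is therefore a level $j$ such that, with $L=L_j$ and $\Lambda=4L$,
$$
aL\geq L_{i_0},\qquad K\Lambda\leq L_i,\qquad e(\Lambda)-e(K\Lambda)\leq\varepsilon .
$$
Pass to a subsequence on which $j$ is constant, and put $r=r_j$.

Let $\omega$ label the chart of $g_t$, and round its coordinates $u,v,z,z'$ to precision $e^{-\Lambda}=r^4$. Put $\mathsf b_t=(\omega,u,z)$ and $\mathsf f_t=(\omega,v,z')$. Up to $\OO(1)$ possibilities, $\gamma_{t,t+\Lambda}$ and $(\omega,v)$ determine each other, and so do $\gamma_{t-\Lambda,t}$ and $(\omega,u)$.

The pair $(\mathsf b_t,\gamma_{t,t+\Lambda})$ locates $g_t$ within $\OO(e^{-\Lambda})$. Hence it locates $g_{t+\Lambda}$ up to a bounded element of $N^-$ and an element of $P$ of size $\OO(e^{-\Lambda})$. This leaves $\OO(1)$ possibilities for $\mathsf b_{t+\Lambda}$. By the chain rule,
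$$
\HH(\gamma_{t,t+K\Lambda})\leq\HH(\mathsf b_t)+\sum_{l=0}^{K-1}\HH(\gamma_{t+l\Lambda,\,t+(l+1)\Lambda}\mid\mathsf b_{t+l\Lambda})+\OO(1),
$$
and $\HH(\mathsf b_t)\leq C\Lambda$. It follows that the mean of $\II(\gamma_{t,t+\Lambda};\mathsf b_t)$ over $t$ is at most $C\varepsilon L$. Reversing time, the same holds for $\II(\gamma_{t-\Lambda,t};\mathsf f_t)$. We can thus fix $t\in\Lambda\Z\cap(0,L_i)$ at which
\begin{equation}\label{e:prod}
\II(v;u,z\mid\omega)+\II(u;v,z'\mid\omega)\leq C\varepsilon L .
\end{equation}

\emph{2. A second unstable leaf.} Let $(u',\tilde z)$ be a conditionally independent copy of $(u,z)$ given $\mathsf f_t$. By~\eqref{e:prod},
\begin{equation}\label{e:prod2}
\II(v;u,z,u'\mid\omega)\leq\II(v;u,z\mid\omega)+\II(u';v,z'\mid\omega)\leq C\varepsilon L .
\end{equation}
The same holds with $\tilde z$ in place of $z$, and also $\II(u;u'\mid\omega)\leq C\varepsilon L$.

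Prescribing $\omega$, and $u$ within $r^a$, leaves $\OO(1)$ values of $\gamma_{t-aL,t}$. This confines $y$ to a $(t-aL,t)$-flat set, which has probability $\OO(r^{a\eta/4})$ by condition (2). By~\eqref{e:fano},
\begin{equation}\label{e:far}
\PP(|u-u'|\geq r^a)\geq9/10 .
\end{equation}

\emph{3. Loops.} Let $\bar v$ be the center of the cube containing $v$ in a grid of mesh $r^{1+a}$. By~\eqref{e:chart}, $\tilde z=h(v)z$ up to $\OO(r^4)$, where $h(v)=c(u',v)^{-1}c(u,v)$.

Conditionally on $(\omega,u,u',\bar v)$, define a Markov chain starting at $z_0=z$. For odd $l$, sample $(v_l,z_l)$ from the law of $(v,\tilde z)$ given $z=z_{l-1}$. For even $l$, sample it from the law of $(v,z)$ given $\tilde z=z_{l-1}$. Put $W=(\omega,u,u',\bar v,z_0)$. Each $(\omega,v_l)$ has the law of $(\omega,v)$, and~\eqref{e:prod2} gives
\begin{equation}\label{e:walk}
\HH(v_1,\dots,v_k\mid W)\geq k\,\HH(v\mid\omega,\bar v)-C\varepsilon L .
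\end{equation}
Linearizing $h$ at $\bar v$, we find that up to $\OO(r^{2+2a})$,
$$
z_k=z_0e^Z,\qquad Z=\sum_{l=1}^kZ_l,\qquad Z_l=(-1)^{l-1}B(v_l-\bar v).
$$
Here $B$ is a bounded linear map into the Lie algebra of $AH$, determined by $W$. By~\eqref{e:nonlin}, its scalar part $B_0:\R^n\to\R$ has norm at least $|u-u'|$.

Since $k$ is even, $(\omega,u,z_k)$ has the law of $\mathsf b_t$. By condition (1), $g_0n_u^+z_0e^Z$ lies almost surely in a fixed enlargement of $\mathcal E_{j,t}$, where $g_0$ is the center of the chart.

Take the law that Definition~\ref{d:thin} attaches to $g_0n_u^+z_0$. It depends only on $W$. Given the whole chain, sample $V=(x',d,X)$ from this law conditioned on the event in that definition. The event has probability at least $\theta^3/C'$, so
$$
\II(V;v_1,\dots,v_k\mid W)\leq3\log(1/\theta)+\OO(1)\leq4\varepsilon L .
$$
Thus~\eqref{e:walk} still holds with $(W,V)$ in place of $W$. Consequently $\II(v_l;W,V\mid\omega,\bar v)\leq C\varepsilon L$ for each $l$, and the total correlation of the $v_l$ given $(W,V)$ is at most $C\varepsilon L$.

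Let $\zeta_l$ be $r^{-1}Z_l^Td$ rounded to $r\Z^n$. Then $|\zeta_l|=\OO(r^a)$, and $x'+\sum\zeta_l$ lies within $\OO(r)$ of $X$.

\emph{4. The translations have entropy.} The antisymmetric part of $Z_l$ does not contribute to $d\cdot Z_l^Td$, so
$$
d\cdot Z_l^Td=\pm|d|^2B_0(v_l-\bar v).
$$
Suppose that $|u-u'|\geq r^a$, and recall that $|d|\geq r^{1-5a}$. Given $(W,V)$, a value of $\zeta_l$ then confines $v_l$ to a slab of thickness $\OO(r^{1+4a})$ inside its cube.

Choose one such slab for each $(\omega,\bar v)$. Locally $v$ is a diffeomorphic function of $e^ty$, with uniform bounds, and $r^{2+2a}\leq r^{1+4a}$. So these slabs correspond to a $(t+(1+a)L,\,t+(1+4a)L)$-flat set of $y$. By condition (2), its probability is $\OO(r^{3a\eta/4})$.

Call a value of $\zeta_l$ \emph{heavy} if its probability given $(W,V)$ is at least $r^{a\eta/4}$. There are at most $r^{-a\eta/4}$ heavy values. Consider the event that $|u-u'|\geq r^a$ and $\zeta_l$ is heavy. If $v_l$ and $(W,V)$ were independent given $(\omega,\bar v)$, it would have probability $\OO(r^{a\eta/2})$. By~\eqref{e:fano} and~\eqref{e:far}, $\zeta_l$ is heavy with probability at most $1/2$. Hence
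$$
\HH(\zeta_l\mid W,V)\geq a\eta L/8=8n\beta L .
$$

For every value of $(W,V)$ these entropies are at most $(n+1)L$. So the values for which their mean over $l$ is at least $4n\beta L$ have probability at least $2\beta$. By Markov's inequality, if $\varepsilon$ is small, one of these values gives total correlation at most $\varepsilon_*L$. This contradicts Lemma~\ref{l:sum}.\qed

\section{Totally geodesic submanifolds}\label{s:tg}

We return to the asymptotic parameter $\lambda$ and prove Theorem~\ref{t:tg}.

\subsection{Spheres at infinity}
Let $\mathcal L$ be the family of lifts of $\Sigma_1,\dots,\Sigma_k$ to $\mathbb H^{n+1}$. A ball of fixed radius meets a bounded number of them. For $\Pi\in\mathcal L$, let $d_\pm(g,\Pi)$ be the length of the component of $g(e_0\pm e_1)$ orthogonal to the span of $\Pi$. Then $d_\pm(ga_t,\Pi)=e^{\pm t}d_\pm(g,\Pi)$, and $d_\pm$ is invariant under $N^\pm$. Where both $d_+$ and $d_-$ are bounded, they are uniformly Lipschitz, and for each $g$ this happens for a bounded number of $\Pi$. Both vanish exactly on the vectors tangent to $\Pi$.

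Pairing with a unit normal to the span of $\Pi$, and using~\eqref{e:n}, gives
\begin{equation}\label{e:quad}
\begin{aligned}
\big|q_-+2q\cdot x+q_+|x|^2\big|&\leq d_-(gn_x^+,\Pi),\\
\big|q_++2q\cdot y+q_-|y|^2\big|&\leq d_+(gn_y^-,\Pi),
\end{aligned}
\end{equation}
where $q\in\R^n$, $|q_\pm|\leq d_\pm(g,\Pi)$ and $|q|^2-q_+q_-=1$. We may choose the normal so that $|q_+|=d_+$. It follows that $d_-(gn_x^+,\Pi)$ is at least the distance from $x$ to a fixed hypersphere of radius $1/d_+(g,\Pi)$, which is a hyperplane if $d_+=0$.

Flowing for time $\log\rho$ gives a \emph{packing bound}. For any ball of radius $\rho$, only a bounded number of $\Pi$ have $1/d_+\geq\rho$ and $d_-(gn_x^+,\Pi)\leq\rho$ at some point $x$ of the ball. The same statements hold with the signs exchanged.

Define the following subsets of $Q$:
$$
E_\varepsilon=\{\exists\Pi:\ 0<d_+\leq\varepsilon,\ d_-\leq d_+^4\},\qquad O_\varepsilon=\{\exists\Pi:\ d_+<\varepsilon,\ d_-<\varepsilon\}.
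$$
The points of $E_\varepsilon$ are moving away from a submanifold after a close approach.

\begin{lemm}\label{l:curv}
Let $X=\{x\mid gn_x^+\in E_\varepsilon\}$ and $Y=\{\xi\mid g'n_\xi^-\in O_\varepsilon\}$. Then $\|1_X(x)1_Y(D)\|\leq C\varepsilon^{1/8}$, uniformly in $g$ and $g'$.
\end{lemm}
\begin{proof}
Assign one $\Pi$ to each point. This partitions $X$ and $Y$ into sets $X^j$ and $Y^k$ on which the radius of the sphere lies in $[2^j,2^{j+1})$ and $[2^k,2^{k+1})$. We allow $k=\infty$.

Fix $j$ and put $\rho=2^j$. By the packing bound, the part of $\bigcup_{k\geq4j}Y^k$ in a ball of radius $\rho^2$ is covered by a bounded number of unit slabs. The $\rho^{-2}$-neighborhood of $X^j$ meets a unit segment in measure at most $C(\rho\cdot\rho^{-2})^{1/2}$. By Lemma~\ref{l:slab}, these two sets contribute at most $C\rho^{-1/4}$ to the norm.

Now fix a finite $k$ and put $\rho=2^k$. The set $\bigcup_{4j>k}X^j$ lies within $1/\rho$ of spheres of radius at least one. Its part in a ball of radius $\rho^{-1/2}$ is therefore covered by a bounded number of slabs of thickness $1/\rho$. The $\rho^{1/2}$-neighborhood of $Y^k$ meets a segment of length $\rho$ in measure at most $C\rho^{3/4}$. By Lemma~\ref{l:slab}, the contribution is at most $C\rho^{-1/8}$.

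It remains to sum over dyadic $\rho\geq1/(2\varepsilon)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:tg}}
Take any $p>1-\mu(S\Sigma_1\cup\dots\cup S\Sigma_k)$. We show that $p\geq1/6000$.

Use Proposition~\ref{p:F} with $R=\delta^{-1/4}$. Under $|F|^2$, consider the \emph{first orbit} $gn^+_{\delta x}a_t$, for $-1.1T_0\leq t\leq0.1T_0$. Under $|\hat F|^2$, consider the \emph{second orbit} $gn^-_{\delta\xi}a_t$, for $-0.1T_0\leq t\leq1.1T_0$. If $|b|\leq1$ and $\|b\|_{\Lip}=\OO(\delta^{-1/10})$, then $b$ has mean $\nu(b)+o(1)$ on either orbit, uniformly over these times.

\emph{1. Departures are rare.} For fixed $\varepsilon$ and large $\lambda$, at each time each orbit lies in $O_\varepsilon$ with probability at least $\mu(\bigcup S\Sigma_l)-o(1)$. Apply Lemma~\ref{l:curv} to $ga_{-T_0}$ and $ga_{T_0}$, together with~\eqref{e:two}. For small $\varepsilon$, the first orbit lies in $E_\varepsilon$ at time $-T_0$ with probability at most some $p'<p$.

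For small $\varepsilon$, the set $E_\varepsilon$ contains the $\delta^{1/10}$-neighborhood of
$$
E'=\{\exists\Pi:\ \delta^{1/50}\leq d_+\leq\varepsilon/2,\ d_-\leq d_+^5\}.
$$
Using a function between $1_{E'}$ and $1_{E_\varepsilon}$, we see that at each time each orbit lies in $E'$ with probability at most $p$. By Markov's inequality, each orbit satisfies
\begin{equation}\label{e:rare}
\text{the total time spent in $E'$ is less than }T_0/2400
\end{equation}
with probability at least $1-2880p$.

Suppose that at some time an orbit has $d_-\leq1$ and $d_+=e^{-s}$ for some $\Pi$, where $120\log(2/\varepsilon)\leq s\leq1.2T_0$. After a further time $s'$ it lies in $E'$, provided that $\log(2/\varepsilon)\leq s-s'\leq s/60$. Therefore
\begin{equation}\label{e:depart}
\text{it spends at least $s/120$ of the next $s$ units of time in }E' .
\end{equation}

\emph{2. Both orbits stay near one lift.} Put $\mathcal L(g)=\{\Pi\mid d_\pm(g,\Pi)\leq\delta^{1/15}\}$. This set has bounded cardinality.

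Let $\varepsilon'=(\varepsilon/2)^{120}$. With probability at least $1-2882p$, the first orbit satisfies~\eqref{e:rare} and lies in $O_{\varepsilon'}$ during more than half of $[-1.1T_0,-T_0]$. By~\eqref{e:rare} and the one-sided maximal inequality, the times that begin an interval of $E'$-density at least $1/120$ have measure less than $T_0/20$. So there is a time $t_0\in[-1.1T_0,-T_0]$, spent in $O_{\varepsilon'}$, that begins no such interval. By~\eqref{e:depart}, the corresponding $\Pi$ has $d_+=e^{-s}$ with $t_0+s>0.1T_0$. At time $0$ this gives $d_+\leq\delta^{1/10}$ and $d_-\leq\delta$. Since $|\delta x|\leq\delta^{3/4}$, we conclude that
\begin{equation}\label{e:slab1}
d_-(gn^+_{\delta x},\Pi)\leq\delta\quad\text{for some }\Pi\in\mathcal L(g).
\end{equation}

With probability at least $1-2880p-o(1)$, the second orbit satisfies~\eqref{e:rare} and $|\xi|\leq R$. At time $0$, each $\Pi\in\mathcal L(g)$ then has $d_-\leq1$ and $d_+=e^{-s}$ with $s\geq T_0/20$. By~\eqref{e:rare} and~\eqref{e:depart}, $s>1.1T_0$. That is,
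\begin{equation}\label{e:slab2}
d_+(gn^-_{\delta\xi},\Pi)\leq\delta^{1.1}\quad\text{for all }\Pi\in\mathcal L(g).
\end{equation}

\emph{3. Conclusion.} Fix $g$ and $\Pi\in\mathcal L(g)$, and let $|x|,|\xi|\leq R$. By~\eqref{e:quad}, conditions~\eqref{e:slab1} and~\eqref{e:slab2} give
$$
|2q\cdot x+q_-/\delta|\leq2,\qquad|2q\cdot\xi+q_+/\delta|\leq2\delta^{1/10},
$$
with the same vector $q$, and $|q|\geq1/2$. By the Hilbert--Schmidt bound in one variable, the product of the two projections has norm $\OO(\delta^{1/20})$. Sum over $\Pi\in\mathcal L(g)$ and apply~\eqref{e:two}. We obtain $(1-2882p)+(1-2880p)\leq1+o(1)$, so $p\geq1/5762$.\qed

\appendix
\section{Three elementary estimates}\label{s:app}

\begin{lemm}\label{l:ld}
Let $\psi$ be sparse on lines. There are $C,\eta>0$ such that, for all $g$ and $L$, the set
$$
\Big\{x\ \Big|\ \int_0^L\psi(gn_x^+a_{-t})\,dt\geq L/2\Big\}
$$
meets every unit segment in measure at most $Ce^{-\eta L}$. If $\psi$ is sparse on cubes, the same holds for $gn_y^-a_t$ and unit cubes.
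\end{lemm}
\begin{proof}
Let $e^q$ be a large integer, and let $\mathcal F_k$ be the partition into segments or cubes of side $e^{-kq}$. Let $h_k$ be the average of the integrand over $t\in\log M_0+[kq,(k+1)q]$. By~\eqref{e:n}, $\mathbf E(h_k\mid\mathcal F_k)\leq1/4$. Also $h_k$ oscillates by at most $CM_0e^{-q}\leq1/10$ on the elements of $\mathcal F_{k+2}$. Apply Azuma's inequality to $\mathbf E(h_k\mid\mathcal F_{k+2})$, separately for even and odd $k$.
\end{proof}

\begin{lemm}\label{l:schur}
1. If $U(x)$ and $V(y)$ are bounded vector valued functions, then multiplying a kernel by $e^{\mathrm iU(x)\cdot V(y)}$ changes its operator norm by at most a constant factor.

2. Let $X,Y\subset r\Z^n$ lie in a fixed ball. The norm of $(r^{n/2}e^{\mathrm ix\cdot y/r})_{X\times Y}$ is comparable to the norm of the integral operator with kernel $r^{-n/2}e^{\mathrm ix\cdot y/r}$ on the unions of the $r$-cubes centered at these points. In particular it is bounded, and it remains bounded if each point is moved by $\OO(r)$.
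\end{lemm}
\begin{proof}
For part~1, expand the exponential in a power series. For part~2, moving points by $\OO(r)$ changes the phase by a term of the form in part~1. Boundedness follows from Plancherel's theorem.
\end{proof}

\begin{lemm}\label{l:slab}
Suppose that the part of $E\subset\R^n$ in any ball of radius $\rho$ is covered by $C_1$ slabs of thickness $\tau$. Suppose also that the $1/\rho$-neighborhood $E'_+$ of $E'\subset\R^n$ has density at most $\vartheta$ on every segment of length $1/\tau$. Then $\|1_{E'}(D)1_E\|^2\leq CC_1\vartheta$.
\end{lemm}
\begin{proof}
Take a Schwartz function $\phi\geq0$ with $\phi\geq1$ on the unit ball and $\hat\phi$ compactly supported. Put $h=1_{E'_+}*\rho^n\phi(\rho\,\cdot)$. Then $1_{E'}\leq Ch$, and $h$ has mean at most $C\vartheta$ on every segment of length $1/\tau$.

The kernel of $h(D)$ is supported within $C\rho$ of the diagonal. Splitting into cubes of side $\rho$ and then into slabs, it is enough to prove $\int h|\hat v|^2\leq C\vartheta\|v\|^2$ for $v$ supported in one slab. On each line normal to the slab, $\hat v$ has spectrum in an interval of length $\tau$. Partition the line into segments $S$ of length $1/\tau$. The Plancherel--P\'olya inequality gives $\sum_S\sup_S|\hat v|^2\leq C\tau\int|\hat v|^2$ on that line, which completes the proof.
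\end{proof}

\end{document}
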